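\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Liouville type theorems for steady Navier--Stokes flows in channels and pipes at arbitrary Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a steady Navier--Stokes flow without backflow in a straight plane channel is the Poiseuille flow. The flux is arbitrary, and no symmetry, periodicity or growth condition is imposed. The same holds for bounded axisymmetric flows in a circular pipe. As an application to Leray's problem with large flux, we show that a flow in a distorted channel tends to the Poiseuille flow in an outlet if and only if it has no backflow far out in that outlet, and that the convergence is then exponential.

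\medskip\noindent{\bf Keywords:} Navier--Stokes equations, Poiseuille flow, Leray's problem, Liouville theorem
\end{abstract}

\section{Introduction}

We study the steady Navier--Stokes equations with the no-slip condition,
\begin{equation}\label{NS}
-\Delta u+(u\cdot\nabla)u=-\nabla p,\qquad \nabla\cdot u=0,\qquad u=0\ \text{ on the walls},
\end{equation}
in the channel $S=\{(x,y):|y|<1\}\subset\R^2$ and in the pipe $P=\{r<1\}\subset\R^3$, where $(r,\theta,z)$ are cylindrical coordinates. Solutions are understood to be smooth up to the walls. The flux $\Phi$ through a cross-section does not depend on the section. It plays the role of the Reynolds number. For each $\Phi$ there is the Poiseuille flow
\[
u_\Phi=\frac{3\Phi}{4}(1-y^2)e_1\quad\text{in }S,\qquad\qquad u_\Phi=\frac{2\Phi}{\pi}(1-r^2)e_z\quad\text{in }P .
\]

Leray's problem asks for a flow with given flux in a distorted channel or pipe which tends to $u_\Phi$ in the straight outlets; see \cite[Chapter XIII]{gal}. Amick \cite{ami} solved it for small $\Phi$. Ladyzhenskaya and Solonnikov \cite{ls} constructed solutions for every $\Phi$, but could identify their behaviour at infinity only for small $\Phi$. What is missing is a Liouville theorem which says that $u_\Phi$ is the only flow in $S$ or $P$. For large $\Phi$, Rabier \cite{rab} studied the invertibility of the linearization at $u_\Phi$. Wang and Xie \cite{wx} (pipe) and Sha, Wang and Xie \cite{swx} (channel) proved uniqueness in a neighbourhood of $u_\Phi$. As far as we know, all uniqueness results for large flux are perturbative.

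We settle the question for flows without backflow, with no restriction on the flux or on the distance from $u_\Phi$. In the channel it is enough to assume something about the partial fluxes
\[
m(x,y)=\int_{-1}^y u_1(x,y')\,dy' .
\]

\begin{thm}\label{thm1}
Let $\Phi\ge0$, and let $(u,p)$ be a solution to \eqref{NS} in $S$ with flux $\Phi$ such that
\begin{equation}\label{hyp}
0\le m\le\Phi\quad\text{in }S .
\end{equation}
Then $u=u_\Phi$. In particular, every solution in $S$ with $u_1\ge0$ is a Poiseuille flow.
\end{thm}

Our second result concerns the pipe. Swirl is allowed.

\begin{thm}\label{thm2}
Let $(u,p)$ be an axisymmetric solution to \eqref{NS} in $P$ with flux $\Phi$. If $u$ is bounded and $u_z\ge0$, then $u=u_\Phi$.
\end{thm}

Both theorems have versions in a semi-infinite outlet, in which a small amount of backflow is tolerated.

\begin{thm}\label{thm3}
Let $\Phi>0$.
\begin{itemize}
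\item[(i)] There is $\delta=\delta(\Phi)>0$ with the following property. If $(u,p)$ solves \eqref{NS} in $S\cap\{x>0\}$ with flux $\Phi$, and $-\delta\le m\le\Phi+\delta$ for all large $x$, then there are $C,\kappa>0$ such that
\[
|u-u_\Phi|+|\nabla(u-u_\Phi)|\le Ce^{-\kappa|x|}\quad\text{for }|x|\ge1 .
\]
\item[(ii)] For $K>0$ there is $\delta=\delta(\Phi,K)>0$ such that the same conclusion, with $z$ in place of $x$, holds for every axisymmetric solution in $P\cap\{z>0\}$ with flux $\Phi$, $|u|\le K$, and $u_z\ge-\delta$ for all large $z$.
\end{itemize}
The same statements hold in the upstream outlets $\{x<0\}$ and $\{z<0\}$.
\end{thm}

\begin{cor}\label{cor}
Let $\Omega\subset\R^2$ be a smooth domain which, outside a bounded set, consists of two straight outlets. Let $u$ be any solution to \eqref{NS} in $\Omega$ with flux $\Phi>0$, for instance one of those constructed in \cite{ls}. Then $u$ tends uniformly to the Poiseuille flow in an outlet if and only if $u$ has no backflow far out in that outlet. In this case the convergence is exponential.
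\end{cor}

\begin{rem}
1. Condition \eqref{hyp} allows closed eddies and stagnation points inside the channel, as well as points of zero wall shear. It excludes regions in which the stream function overshoots its wall values, such as separation bubbles.

2. We do not prove that backflow is impossible, so Leray's problem for large flux remains open without a sign condition. By Theorem \ref{thm3}, a plane solution that fails to converge must carry a reversed flux of size at least $\delta(\Phi)$ arbitrarily far out in an outlet.

3. For the Euler equations, Hamel and Nadirashvili \cite{hn} proved that a steady flow in a strip whose speed stays away from zero is a shear flow. Theorem \ref{thm1} is a viscous counterpart, obtained by a different method.
\end{rem}

The idea of our first step comes from the work of Chae and Wolf \cite{cw} on Leray's self-similar profiles. They first use a local estimate which does not involve the pressure to turn weak information at spatial infinity into pointwise bounds. They then conclude by means of the head pressure, following \cite{nrs,tsa}. The first step has an analogue here, and it is the reason why Theorem \ref{thm1} needs no growth condition (Section 2).

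In the second step the maximum principle for $\Pi=p+\frac12|u|^2$ is of no use, since $\Pi$ is unbounded and unknown on the walls. We use instead the balance $u\cdot\nabla\Pi=u\cdot\Delta u$ along streamlines. We give each streamline the weight $1/w$, where $w$ is the speed of the Poiseuille streamline with the same partial flux. Subtracting the weighted balance from the balance of momentum amounts to testing \eqref{NS} with the solenoidal field $e_1-u/w$. The inertial terms become exact derivatives in $x$, so the size of $\Phi$ is irrelevant. The main point is that the remaining viscous terms form a sum of squares, however far $u$ is from $u_\Phi$.

Two ingredients have precedents. At the linear level our multiplier is the quotient of the stream function by the background velocity, which was used by Guo and Iyer \cite{gi} for steady Prandtl expansions. The integration by parts in \eqref{boch} is of the kind used for entropy estimates for the thin film equation \cite{dgg}.

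\section{Local estimates without pressure}

For a solution in the channel with $\Phi>0$ we put $\lambda=3\Phi/4$ and $\psi=m/\lambda-\frac23$. Then $u=\lambda b$ with $b=(\psi_y,-\psi_x)$. The vorticity equation and the boundary conditions read
\begin{equation}\label{psi}
\Delta\zeta=\lambda\,b\cdot\nabla\zeta,\quad \zeta=\Delta\psi;\qquad \psi=\pm\tfrac23,\quad \nabla\psi=0\quad\text{for }y=\pm1 .
\end{equation}
The Poiseuille flow corresponds to $\psi_*=y-y^3/3$, and \eqref{hyp} means $|\psi|\le\frac23$.

\begin{lem}\label{loc2}
Let $\psi$ be a smooth solution to \eqref{psi} in $(x_0-1,x_0+1)\times[-1,1]$ with $|\psi|\le1$. Then $|\nabla^k\psi(x_0,y)|\le C(k,\lambda)$ for all $k\ge0$ and $|y|\le1$.
\end{lem}

\begin{proof}
The function $\varphi=\psi-\psi_*$ vanishes on the walls together with its gradient. Moreover $|\varphi|\le2$ and $b\cdot\nabla\varphi=(1-y^2)\varphi_x$. Let $\eta\in C_c^\infty(x_0-1,x_0+1)$ satisfy $0\le\eta\le1$ and $\eta=1$ for $|x-x_0|\le\frac12$. Testing \eqref{psi} with $\eta^4\varphi$ gives
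\[
\int\Delta\varphi\,\Delta(\eta^4\varphi)=-\lambda\int(\Delta\varphi-2y)\big(\eta^4(1-y^2)\varphi_x+(\eta^4)'\varphi\psi_y\big).
\]
Since $\varphi$ is bounded, it follows that
\[
\int\eta^4|\Delta\varphi|^2\le C\int(1+|\Delta\varphi|)(\eta^3|\nabla\varphi|+\eta^2),
\]
and therefore $\int\eta^4|\Delta\varphi|^2\le C+C\int\eta^2|\nabla\varphi|^2$. On the other hand,
\[
\int\eta^2|\nabla\varphi|^2=-\int\eta^2\varphi\Delta\varphi+\frac12\int(\eta^2)''\varphi^2\le C+C\Big(\int\eta^4|\Delta\varphi|^2\Big)^{1/2}.
\]
So both integrals are bounded by $C(\lambda)$, and $\eta^2\varphi$ is bounded in $W^{2,2}_0$.

Consequently $\zeta b$ is bounded in $L^{3/2}$ for $|x-x_0|<\frac12$. We apply the local $L^q$ estimates for the Dirichlet problem \cite{adn} to $\Delta^2\psi=\lambda\nabla\cdot(\zeta b)$ on shrinking rectangles. They bound $\psi$ in $W^{3,3/2}\subset W^{2,6}$, then in $W^{3,6}$, and then in every $W^{k,6}$.
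\end{proof}

\begin{lem}\label{loc3}
Let $(u,p)$ solve \eqref{NS} in $\overline P\cap\{|z-z_0|\le2\}$ with $|u|\le K$. Then $|\nabla^ku|\le C(k,K)$ on the section $\{z=z_0\}$ for all $k\ge0$.
\end{lem}

\begin{proof}
For $1\le t\le2$ let $Q_t=P\cap\{|z-z_0|<t\}$, and let $p_t$ be the mean of $p$ over $Q_t$. By the solvability of the divergence equation in $W^{1,2}_0(Q_t)$ \cite[Section III.3]{gal},
\[
\|p-p_t\|_{L^2(Q_t)}\le C\big(\|\nabla u\|_{L^2(Q_t)}+K^2\big),
\]
with $C$ independent of $t$. For $1\le s<t$ we test \eqref{NS} with $\eta(z)^2u$, where $\eta$ is a cut-off function for $Q_s\subset Q_t$. This gives
\[
\|\nabla u\|^2_{L^2(Q_s)}\le\tfrac12\|\nabla u\|^2_{L^2(Q_t)}+C(K)(t-s)^{-2}.
\]
The usual iteration lemma \cite[Chapter V]{gia} bounds $\nabla u$, and hence $p-p_1$, in $L^2(Q_1)$. The assertion now follows by iterating the local estimates for the Stokes system \cite[Sections IV.4, IV.5]{gal}.
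\end{proof}

We shall also use that solutions to \eqref{NS} are real analytic in the interior \cite{mor}. Thus the level sets of a nonconstant stream function have measure zero.

\section{Proof of Theorem \ref{thm1}}

If $\Phi=0$, then $m=0$ and $u=(m_y,-m_x)=0$. For $\Phi>0$ the theorem is the first part of the following proposition.

\begin{prop}\label{prop2}
Let $I$ be $\R$ or an open half-line, and let $\psi$ be a smooth solution to \eqref{psi} in $I\times[-1,1]$ with $|\psi|\le\frac23$. If $I=\R$, then $\psi=\psi_*$. If $I$ is a half-line, then $\psi-\psi_*$ and each of its derivatives decay exponentially as $|x|\to\infty$.
\end{prop}

\begin{proof}
Let $I'$ be the set of points of $I$ at distance more than $2$ from $\partial I$. We work in $I'\times[-1,1]$. The constants $C$ depend only on $\lambda$.

\medskip\noindent{\it Step 1. The height of the corresponding Poiseuille streamline.}
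We regularize the Poiseuille profile at the walls. For $0\le\eps\le\frac12$ put
\[
a=1-\tfrac32\eps,\qquad U(s)=a(1-s^2)+\eps,\qquad \Psi(s)=\int_0^sU .
\]
Then $\frac14\le a\le1$, $U\le1$, and $\Psi$ maps $[-1,1]$ increasingly onto $[-\frac23,\frac23]$. Define
\[
v=\Psi^{-1}(\psi),\qquad T=y-v .
\]
From now on $U$ and $U'$ are evaluated at $v$, and $\eps>0$. Objects with $\eps=0$ carry the index $0$. The function $v$ is smooth up to the walls, where $T=0$ and $\nabla v=0$. We have
\begin{equation}\label{A}
\nabla\psi=U\nabla v,\qquad A:=U\nabla^2v=\nabla^2\psi-U'\,\nabla v\otimes\nabla v .
\end{equation}

Extend $\psi$ by $\pm\frac23$ for $\pm y>1$. By Lemma \ref{loc2} the extension has bounded first and second derivatives. Lemma \ref{gla}, applied to $\frac23\pm\psi\ge0$, gives $|\nabla\psi|^2\le C(\frac23-|\psi|)$. Since
\[
\tfrac23-|\psi|=\int_{|v|}^1U(s)\,ds\le(1-|v|)\,U\le4U^2,
\]
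we obtain, uniformly in $\eps$,
\begin{equation}\label{bd}
|\nabla v|+|A|\le C .
\end{equation}

As $\eps\to0$, $v\to v_0$ uniformly, and $v_0$ is Lipschitz. By \eqref{A}, $\nabla v\to\nabla v_0$ and $A\to A_0$ wherever $|\psi|<\frac23$, hence almost everywhere. The function
\[
D(x)=\int_{-1}^1\big(|\nabla T_0|^2+|A_0|^2\big)\,dy
\]
is bounded on $I'$. We are going to prove that
\begin{equation}\label{sv}
\int\eta D\,dx\le C\int(|\eta'|+|\eta''|)D\,dx\qquad\text{for all }0\le\eta\in C_c^\infty(I').
\end{equation}

\medskip\noindent{\it Step 2. The identity.}
We multiply \eqref{psi} by $T$ and integrate in $y$. Let
\[
\tau_\pm(x)=\mp\zeta(x,\pm1)=\mp\psi_{yy}(x,\pm1)
\]
be the wall shears. They are nonnegative because $|\psi|\le\frac23$.

We begin with the viscous term. Set
\[
B=\tfrac13U'|\nabla v|^2\nabla v+\tfrac23U\big(\Delta v\,\nabla v-\nabla^2v\,\nabla v\big).
\]
In the divergence of $B$ the terms containing $\nabla^2v(\nabla v,\nabla v)$ cancel. Since $U''=-2a$,
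\[
\nabla\cdot B=-\tfrac{2a}3|\nabla v|^4+U'|\nabla v|^2\Delta v+\tfrac23U\big((\Delta v)^2-|\nabla^2v|^2\big).
\]
Together with $\zeta=U\Delta v+U'|\nabla v|^2$ this yields
\begin{equation}\label{boch}
\zeta\Delta v=\nabla\cdot B+\frac{q(A)}U+\frac{2a}3|\nabla v|^4,\qquad q(A):=\tfrac13(\tr A)^2+\tfrac23|A|^2 .
\end{equation}
Now $T\Delta\zeta=\nabla\cdot(T\nabla\zeta-\zeta\nabla T)-\zeta\Delta v$. On the walls $T=0$, $T_y=1$ and $B=0$. Hence
\begin{equation}\label{visc}
\int T\Delta\zeta\,dy=\tau_-+\tau_+-\int\Big(\frac{q(A)}U+\frac{2a}3|\nabla v|^4\Big)dy+\frac d{dx}\int(T\zeta_x+\zeta v_x-B_1)\,dy .
\end{equation}
Here $B_1=\frac13U'|\nabla v|^2v_x+\frac23U(v_xv_{yy}-v_yv_{xy})$. Using
\[
\int Uv_yv_{xy}\,dy=-\int v_x(U'v_y^2+Uv_{yy})\,dy,
\]
we find
\[
\int(\zeta v_x-B_1)\,dy=\int v_x\big(A_{11}-\tfrac13A_{22}+\tfrac23U'v_x^2\big)\,dy .
\]
Furthermore, with $h=\zeta-U'=\tr A+U'(|\nabla v|^2-1)$,
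\[
T\zeta_x=(Th)_x+v_xh-2aTv_x .
\]

We turn to the inertial term. Since $v$ is constant on streamlines, $b\cdot\nabla T=-\psi_x$. Therefore
\[
T\,b\cdot\nabla\zeta=\nabla\cdot(T\zeta b)+\psi_x\Delta\psi=\nabla\cdot(T\zeta b)+\tfrac12(\psi_x^2-\psi_y^2)_x+(\psi_x\psi_y)_y .
\]
An integration by parts and $\psi_y=Uv_y$ give
\begin{equation}\label{ent}
\int\big(T\psi_{yy}\psi_y-\tfrac12\psi_y^2\big)dy=\int\psi_y^2\big(\tfrac12v_y-1\big)dy=\frac12\int U^2v_y(v_y-1)^2dy-\frac12\int U^2v_y\,dy .
\end{equation}
The last integral equals $\int_{-1}^1U(s)^2ds$ and does not depend on $x$. Thus
\begin{equation}\label{iner}
\int T\,b\cdot\nabla\zeta\,dy=\frac d{dx}\int\Big(T\psi_{xx}\psi_y+\tfrac12\psi_x^2+\tfrac12U^2v_y(v_y-1)^2\Big)dy .
\end{equation}

Combining \eqref{psi}, \eqref{visc} and \eqref{iner}, we arrive at
\begin{equation}\label{main}
\int\Big(\frac{q(A)}U+\frac{2a}3|\nabla v|^4\Big)dy-\tau_--\tau_+=F'+G'',
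\end{equation}
where $G=\int Th\,dy$ and
\begin{align*}
F={}&\int v_x\big(A_{11}-\tfrac13A_{22}+\tfrac23U'v_x^2+h-2aT\big)\,dy\\
&-\lambda\int\Big(T\psi_{xx}\psi_y+\tfrac12\psi_x^2+\tfrac12U^2v_y(v_y-1)^2\Big)dy .
\end{align*}
Recall that $\nabla T=(-v_x,1-v_y)$, $\psi_x=Uv_x$ and $\psi_{xx}=A_{11}+U'v_x^2$. By \eqref{bd}, $|h|\le C(|A|+|\nabla T|)$. So every term in $F$ and $G$ is at least quadratic in $(T,\nabla T,A)$, and Poincar\'e's inequality gives
\begin{equation}\label{FG}
|F|+|G|\le C\int\big(|\nabla T|^2+|A|^2\big)\,dy .
\end{equation}

\medskip\noindent{\it Step 3. The left-hand side of \eqref{main} as $\eps\to0$.}
We have
\[
|\nabla v|^4=1+4(v_y-1)+2|\nabla T|^2+(|\nabla v|^2-1)^2,\qquad \int(v_y-1)\,dy=0 .
\]
Therefore
\begin{equation}\label{jen}
\frac{2a}3\int|\nabla v|^4dy\ge\frac{4a}3+\frac{4a}3\int|\nabla T|^2dy .
\end{equation}

The wall shears are controlled by the part of $q(A)/U$ which concentrates at the walls. Fix $x$ and $L>0$. Write $\tau=\tau_-(x)$ and $y=-1+\eps\sigma$ with $0\le\sigma\le L$. By Taylor's formula,
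\begin{gather*}
\psi+\tfrac23=\tfrac12\eps^2\tau\sigma^2+O(\eps^3),\qquad \nabla\psi=(0,\eps\tau\sigma)+O(\eps^2),\\
\nabla^2\psi=\operatorname{diag}(0,\tau)+O(\eps).
\end{gather*}
In particular $v\to-1$ and $U'\to2$. It follows that
\[
U^2=\eps^2+2\int_{-1}^vU'(s)U(s)\,ds=\eps^2+(4+o(1))(\psi+\tfrac23).
\]
Hence, by \eqref{A}, uniformly in $\sigma\in[0,L]$,
\[
\frac U\eps\to(1+2\tau\sigma^2)^{1/2},\qquad A\to\operatorname{diag}\Big(0,\frac\tau{1+2\tau\sigma^2}\Big).
\]
Consequently
\[
\int_{-1}^{-1+\eps L}\frac{q(A)}U\,dy\longrightarrow\int_0^L\frac{\tau^2\,d\sigma}{(1+2\tau\sigma^2)^{5/2}} .
\]
As $L\to\infty$ the right-hand side increases to $\frac{\sqrt2}3\tau^{3/2}$. The upper wall is treated in the same way. Between the two layers we use $q(A)/U\ge\frac23|A|^2$. Writing $\tau_\pm=2s_\pm^2$ with $s_\pm\ge0$, we conclude that for almost every $x$
\[
\liminf_{\eps\to0}\int\frac{q(A)}U\,dy\ge\frac23\int|A_0|^2dy+\frac43(s_-^3+s_+^3).
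\]
Together with \eqref{jen} this shows that the lower limit of the left-hand side of \eqref{main} is at least
\[
\frac23D+\frac23\sum_\pm(2s_\pm^3-3s_\pm^2+1)=\frac23D+\frac23\sum_\pm(s_\pm-1)^2(2s_\pm+1)\ge\frac23D .
\]

We now multiply \eqref{main} by $\eta$, integrate in $x$, and let $\eps\to0$. On the left we use Fatou's lemma, which applies because $\tau_\pm$ is bounded. On the right we integrate by parts and use \eqref{FG}, \eqref{bd} and dominated convergence. This proves \eqref{sv}.

\medskip\noindent{\it Step 4. Conclusion.}
Since $|\psi-\psi_*|=|\Psi_0(v_0)-\Psi_0(y)|\le|T_0|$, we have $\int|\psi-\psi_*|^2dy\le CD$. We apply Lemma \ref{svl} to \eqref{sv}. If $I=\R$, then $D=0$ and $\psi=\psi_*$. If $I$ is a half-line, the $L^2$ norm of $\psi-\psi_*$ over $(x,x+1)\times(-1,1)$ decays exponentially. Interpolation with the bounds of Lemma \ref{loc2} completes the proof.
\end{proof}

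\section{Proof of Theorem \ref{thm2}}

Theorem \ref{thm2} is the first part of the following proposition.

\begin{prop}\label{prop3}
Let $J$ be $\R$ or an open half-line. Let $(u,p)$ be an axisymmetric solution to \eqref{NS} in $P\cap\{z\in J\}$ with flux $\Phi$, $|u|\le K$ and $u_z\ge0$. If $J=\R$, then $u=u_\Phi$. If $J$ is a half-line, then $u-u_\Phi$ and its gradient decay exponentially as $|z|\to\infty$.
\end{prop}

\begin{proof}
If $J$ is a half-line, we remove a bounded part of it whenever necessary. By Lemma \ref{loc3} we may then assume that all derivatives of $u$ are bounded. We use the variables
\[
x=2z\in I:=2J,\qquad y=r^2\in[0,1].
\]
As $u$ is smooth and axisymmetric, $u_z$, $u_r/r$ and $u_\theta/r$ are smooth functions of $(x,y)\in I\times[0,1]$ with bounded derivatives. Constants may depend on $\Phi$ and $K$.

\medskip\noindent{\it Step 1. The swirl.}
The function $\Gamma=ru_\theta$ satisfies $u\cdot\nabla\Gamma=\Delta\Gamma-\frac2r\partial_r\Gamma$ and vanishes for $r=0$ and $r=1$. We multiply by $\eta(z)\Gamma$ and integrate over $P$. The last term gives no contribution, so
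\[
\int_P\eta|\nabla\Gamma|^2=\frac12\int_P\Gamma^2(\eta''+u_z\eta').
\]
By Poincar\'e's inequality, Lemma \ref{svl} applies to the integral of $|\nabla\Gamma|^2$ over cross-sections. If $J=\R$, it gives $\Gamma=0$. Otherwise it shows, after interpolation, that $\Gamma/y=u_\theta/r$ and its first derivatives decay exponentially.

If $\Phi=0$, then $u_z=u_r=0$, and we are done. From now on let $\Phi>0$.

\medskip\noindent{\it Step 2. The stream function.}
Put $\lambda=2\Phi/\pi$, and define $\psi$ by $u_z=\lambda\psi_y$ and $\psi(x,0)=0$. Then $ru_r=-\lambda\psi_x$ and $\psi_y\ge0$. For $y=1$ we have $\psi=\frac12$ and $\nabla\psi=0$. The Poiseuille flow corresponds to $\psi_*=y-y^2/2$. The azimuthal vorticity is $\omega_\theta=-2\lambda r\zeta$, where
\[
\zeta=\psi_{yy}+\psi_{xx}/y .
\]
The equation $u\cdot\nabla(\omega_\theta/r)=(\Delta+\frac2r\partial_r)(\omega_\theta/r)+\partial_z(\Gamma^2)/r^4$ becomes
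\begin{equation}\label{pz}
(y\zeta)_{yy}+\zeta_{xx}=\frac\lambda2(\psi_y\zeta_x-\psi_x\zeta_y)+f,\qquad f=\frac1{4\lambda}\Big(\frac{\Gamma^2}{y^2}\Big)_x .
\end{equation}
By Step 1, $f=0$ if $J=\R$, and $f$ decays exponentially otherwise.

For $0\le\eps\le\frac14$ we now put
\[
a=1-2\eps,\qquad U(s)=a(1-s)+\eps,\qquad\Psi(s)=\int_0^sU,\qquad v=\Psi^{-1}(\psi),\qquad T=y-v,
\]
with the same conventions as in Section 3. Then $0\le v\le1$, $v_y\ge0$, $U\le1$ and $U'=-a$. For $y=0$ and $y=1$ we have $T=v_x=0$, and for $y=1$ also $v_y=0$. Moreover
\begin{equation}\label{U2}
U^2=\eps^2+2a(\tfrac12-\psi).
\end{equation}
Set
\[
\alpha=Uv_{xx}=\psi_{xx}+av_x^2,\qquad\beta=Uv_{yy}=\psi_{yy}+av_y^2 .
\]
Since $\psi\le Cy$, there is $y_0\in(0,1)$ such that $\psi\le\frac14$, and hence $U\ge\frac12$, for $y\le y_0$. For $y\ge y_0$ we apply Lemma \ref{gla} to $\frac12-\psi$, extended by zero for $y>1$. In view of \eqref{U2} this gives $|\nabla\psi|\le CU$. As $|\psi_x|+|\psi_{xx}|\le Cy$, we obtain, uniformly in $\eps$,
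\begin{equation}\label{bd3}
|v_y|+|\beta|\le C,\qquad|v_x|+|\alpha|\le Cy .
\end{equation}
Define
\[
D_\eps(x)=\int_0^1\Big((v_y-1)^2+\frac{v_x^2}y+y\beta^2+\frac{\alpha^2}y\Big)dy .
\]
These functions are uniformly bounded. As before, they converge almost everywhere to $D=D_0$.

\medskip\noindent{\it Step 3. The identity.}
Let $\tau=-\zeta(x,1)=-\psi_{yy}(x,1)\ge0$. Two integrations by parts give
\begin{equation}\label{p1}
\int T\big((y\zeta)_{yy}+\zeta_{xx}\big)dy=\tau+\frac d{dx}\int(T\zeta_x+\zeta v_x)\,dy-\int\zeta(yv_{yy}+v_{xx})\,dy .
\end{equation}
Since $\zeta=\beta-av_y^2+(\alpha-av_x^2)/y$, the last integrand is
\[
U\Big(yv_{yy}^2+2v_{xx}v_{yy}+\frac{v_{xx}^2}y\Big)-a\Big(yv_y^2v_{yy}+v_y^2v_{xx}+v_x^2v_{yy}+\frac{v_x^2v_{xx}}y\Big).
\]
With $X=\int v_xv_yv_{xy}\,dy$ we have
\begin{gather*}
\int yv_y^2v_{yy}\,dy=-\frac13\int v_y^3\,dy,\qquad\int v_x^2v_{yy}\,dy=-2X,\\
\int v_y^2v_{xx}\,dy=\frac d{dx}\int v_xv_y^2\,dy-2X .
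\end{gather*}
Integrating the identity
\[
U(v_{xx}v_{yy}-v_{xy}^2)=(Uv_xv_{yy})_x-(Uv_xv_{xy})_y+a(v_x^2v_{yy}-v_xv_yv_{xy})
\]
in $y$, we also get
\[
3aX=\frac d{dx}\int v_x\beta\,dy-\int U(v_{xx}v_{yy}-v_{xy}^2)\,dy .
\]
Eliminating $X$, we find
\begin{equation}\label{p2}
\int\zeta(yv_{yy}+v_{xx})\,dy=E+\frac d{dx}\int v_x\Big(\frac43\beta-av_y^2-\frac{av_x^2}{3y}\Big)dy,
\end{equation}
where
\[
E=\int\Big(\frac qU+\frac43Uv_{xy}^2+\frac a3v_y^3\Big)dy,\qquad q=y\beta^2+\frac23\alpha\beta+\frac{\alpha^2}y\ge\frac23\Big(y\beta^2+\frac{\alpha^2}y\Big).
\]

For the inertial term we use $\psi_x\zeta=(\psi_x\psi_y)_y+\frac12(\psi_x^2/y-\psi_y^2)_x$ and \eqref{ent}. Exactly as in \eqref{iner},
\begin{equation}\label{p3}
\int T(\psi_y\zeta_x-\psi_x\zeta_y)\,dy=\frac d{dx}\int\Big(\frac{T\psi_{xx}\psi_y}y+\frac{\psi_x^2}{2y}+\frac12U^2v_y(v_y-1)^2\Big)dy .
\end{equation}
Finally, put $h=\zeta+a=\beta+\alpha/y-a(v_y^2-1)-av_x^2/y$, so that $T\zeta_x=(Th)_x+v_xh$. From \eqref{pz} and \eqref{p1}--\eqref{p3} we obtain
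\begin{equation}\label{main3}
E-\tau=F'+G''-\int Tf\,dy,
\end{equation}
where $G=\int Th\,dy$ and
\begin{align*}
F={}&\int v_x\Big(\frac\alpha y-\frac\beta3-\frac{2av_x^2}{3y}+h\Big)dy\\
&-\frac\lambda2\int\Big(\frac{T\psi_{xx}\psi_y}y+\frac{\psi_x^2}{2y}+\frac12U^2v_y(v_y-1)^2\Big)dy .
\end{align*}
Note that $T^2\le y\int_0^1(v_y-1)^2dy$. Hence \eqref{bd3} and the Cauchy--Schwarz inequality give
\begin{equation}\label{FG3}
|F|+|G|\le CD_\eps .
\end{equation}

\medskip\noindent{\it Step 4. Coercivity.}
We have $v_y^3=1+3(v_y-1)+(v_y-1)^2(v_y+2)$, $v_y\ge0$ and $\int(v_y-1)\,dy=0$. Therefore
\begin{equation}\label{c1}
\frac a3\int v_y^3\,dy\ge\frac a3+\frac{2a}3\int(v_y-1)^2dy .
\end{equation}

Next we estimate $v_x$. The norms below are those of $L^2(0,1)$. Since $\partial_yU=-av_y$,
\[
\|v_x\|^2=\frac2a\int Uv_xv_{xy}\,dy+\int v_x^2(1-v_y)\,dy\le C\|v_x\|\big(\|U^{1/2}v_{xy}\|+\|v_y-1\|\big).
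\]
For $y\le y_0$ we have in addition $v_x^2\le y\int_0^{y_0}v_{xy}^2\,dy\le2y\|U^{1/2}v_{xy}\|^2$. Thus
\begin{equation}\label{c2}
\int\frac{v_x^2}y\,dy\le C\int\big(Uv_{xy}^2+(v_y-1)^2\big)dy .
\end{equation}

At the wall we put $y=1-\eps\sigma$ with $0\le\sigma\le L$. By \eqref{U2} and Taylor's formula, as $\eps\to0$,
\[
\frac U\eps\to(1+\tau\sigma^2)^{1/2},\qquad\alpha\to0,\qquad\beta\to-\frac\tau{1+\tau\sigma^2},
\]
uniformly in $\sigma$. Arguing as in Step 3 of Section 3, and using $\int_0^\infty\tau^2(1+\tau\sigma^2)^{-5/2}d\sigma=\frac23\tau^{3/2}$, we get for almost every $x$
\begin{equation}\label{c3}
\liminf_{\eps\to0}\int\frac qU\,dy\ge\frac23\tau^{3/2}+\frac23\int\Big(y\beta_0^2+\frac{\alpha_0^2}y\Big)dy .
\end{equation}
Since $\frac23\tau^{3/2}-\tau+\frac13\ge0$, the estimates \eqref{c1}--\eqref{c3} yield $\liminf_{\eps\to0}(E-\tau)\ge cD$ with a constant $c>0$.

We multiply \eqref{main3} by $0\le\eta\in C_c^\infty(I)$ and let $\eps\to0$. By Fatou's lemma and \eqref{FG3},
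\[
\int\eta D\,dx\le C\int(|\eta'|+|\eta''|)D\,dx+C\int\eta\,\sup_y|f|\,dx .
\]
We apply Lemma \ref{svl} and use $\int|\psi-\psi_*|^2dy\le\int T_0^2\,dy\le D$. If $J=\R$, we get $\psi=\psi_*$. Otherwise, by interpolation, $\psi-\psi_*$ and each of its derivatives decay exponentially. Since $u_z=\lambda\psi_y$ and $u_r/r=-\lambda\psi_x/y$, this and Step 1 prove the proposition.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

Consider part (i) in the outlet $\{x>0\}$. We claim that if $\delta$ is small enough, then $u_1\ge0$ for all large $x$.

Suppose that this is false. Then there are $\delta_j\to0$, solutions $u^j$ with flux $\Phi$, and points $(x_j,y_j)$ such that
\[
u^j_1(x_j,y_j)<0,\qquad -\delta_j\le m^j\le\Phi+\delta_j\quad\text{for }|x-x_j|<j .
\]
We translate $x_j$ to $0$. For large $j$ the stream functions satisfy $|\psi^j|\le1$. By Lemma \ref{loc2} a subsequence of $u^j$ converges in $C^k$ on compact subsets of $\overline S$, for every $k$. The limit solves \eqref{NS} in $S$ and satisfies \eqref{hyp}, so it equals $u_\Phi$ by Theorem \ref{thm1}. The convergence holds in $C^1$, and $u^j=0$ on the walls. Therefore
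\[
|u^j_1(0,y)-\lambda(1-y^2)|\le o(1)\,(1-|y|)\qquad\text{uniformly in }y .
\]
Thus $u^j_1(0,\cdot)\ge0$ for large $j$, which is a contradiction.

The claim shows that \eqref{hyp} holds for all large $x$, and Proposition \ref{prop2} gives the exponential convergence. Part (ii) follows in the same way from Lemma \ref{loc3}, Theorem \ref{thm2} and Proposition \ref{prop3}. Both propositions hold on arbitrary half-lines, so the upstream outlets are covered as well. \qed

\medskip\noindent{\it Proof of Corollary \ref{cor}.}
After a rigid motion and a scaling, which do not change $\Phi$, the outlet is one half of $S$. If there is no backflow far out, or if $u-u_\Phi\to0$ uniformly, then the hypothesis of Theorem \ref{thm3}(i) holds. Hence $u-u_\Phi\to0$ exponentially in $C^1$. As in the proof above, this implies $u_1\ge0$ for large $|x|$. \qed

\appendix
\section{Two elementary lemmas}

The first lemma is Glaeser's inequality \cite{gla}.

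\begin{lem}\label{gla}
Let $0<d\le1$, and let $g\ge0$ be of class $C^{1,1}$ in the closed disc of radius $d$ about $\xi$. If $|\nabla g|\le M$ and $|\nabla^2g|\le M$ in this disc, then $|\nabla g(\xi)|^2\le2Md^{-1}g(\xi)$.
\end{lem}

\begin{proof}
The vector $k=-dM^{-1}\nabla g(\xi)$ has length at most $d$. Hence
\[
0\le g(\xi+k)\le g(\xi)+k\cdot\nabla g(\xi)+\frac M2|k|^2\le g(\xi)-\frac d{2M}|\nabla g(\xi)|^2 .\qedhere
\]
\end{proof}

The second is a standard estimate of Saint-Venant type; compare \cite{ls}.

\begin{lem}\label{svl}
Let $I$ be $\R$ or an open half-line, and let $D\ge0$ be bounded and measurable on $I$. Suppose that for some $C_0,\kappa_0>0$ and $\mu\ge0$,
\[
\int\eta D\le C_0\int(|\eta'|+|\eta''|)D+\mu\int\eta\,e^{-\kappa_0|x|}\qquad\text{for all }0\le\eta\in C_c^\infty(I).
\]
If $I=\R$ and $\mu=0$, then $D=0$ almost everywhere. If $I$ is a half-line, then $\int_{I\cap\{|x|>t\}}D\le Ce^{-\kappa t}$ for some $C,\kappa>0$ and all $t>0$.
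\end{lem}

\begin{proof}
Let $[s,t+1]\subset I$ with $t>s+1$. Taking $\eta=1$ on $[s+1,t]$ and $\eta=0$ outside $[s,t+1]$, we get
\[
\int_{s+1}^tD\le C_1\Big(\int_s^{s+1}D+\int_t^{t+1}D\Big)+\mu\int_s^{t+1}e^{-\kappa_0|x|}dx .
\]
The right-hand side is bounded independently of $s$ and $t$, so $D$ is integrable. In the first case we let $s\to-\infty$ and $t\to\infty$. In the second case we may assume that $I$ is unbounded to the right. Put $H(s)=\int_s^\infty D$. Letting $t\to\infty$, we obtain
\[
(1+C_1)H(s+1)\le C_1H(s)+Ce^{-\kappa_0s}
\]
for large $s$, and the assertion follows by iteration.
\end{proof}

\end{document}
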